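\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Int}{int}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]

\title[Yau's problem for anisotropic mean curvatures]{Yau's problem for higher order anisotropic mean curvatures}
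\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a smooth uniformly convex norm on $\R^{n+1}$ and let $2\leq r\leq n$. We prove that a closed connected \emph{immersed} hypersurface with constant $r$-th anisotropic mean curvature is a rescaled and translated Wulff shape. This removes the embeddedness assumption from the theorem of He, Li, Ma and Ge for all such norms, and for $r=2$ it solves Yau's problem on constant scalar curvature in all the corresponding normed spaces. The main step is an affinely invariant criterion, in terms of double normals, for an immersed hypersurface to bound an immersed manifold. Its proof uses microlocal sheaf theory.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $n\geq2$, and $F$ is a smooth positive function on the unit sphere $S^n\subset\R^{n+1}$ for which
\begin{equation}\label{convex}
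A_F(x)=(D^2F+FI)_x>0\quad\text{on } x^\perp,\qquad x\in S^n.
\end{equation}
The Wulff shape $W_F$ is the convex hypersurface with support function $F$. It is parametrized by $\phi(x)=F(x)x+(\grad_{S^n}F)_x$, and $\dif\phi=A_F$. If $F$ is even, that is, the restriction of a norm, then $W_F$ is centrally symmetric.

By a \emph{closed hypersurface} we mean a smooth immersion $X\colon M\to\R^{n+1}$ of a compact connected $n$-manifold without boundary, together with a unit normal field $\nu$. We regard the second fundamental form $h_p=-\dif\nu_p$ as a symmetric endomorphism of, or a quadratic form on, the subspace $\nu(p)^\perp$. The operator $S_F=A_F(\nu)\circ h$ has real eigenvalues $\lambda_1\geq\cdots\geq\lambda_n$, the anisotropic principal curvatures. With $\sigma_r$ their $r$-th elementary symmetric function, the $r$-th anisotropic mean curvature is $H^F_r=\sigma_r/\binom nr$. For $F\equiv1$ this is the usual $H_r$, and $H_2$ is the normalized scalar curvature.

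Alexandrov \cite{A} for $r=1$, and Ros \cite{R} for all $r$ (see also \cite{MR}), showed that round spheres are the only embedded closed hypersurfaces with constant $H_r$. He, Li, Ma and Ge obtained the anisotropic counterpart, and so answered a question of Morgan \cite{Mo}:

\begin{theorem}\label{embedded}(\cite{HLMG})
An embedded closed hypersurface on which $H^F_r$ is constant, for some $1\leq r\leq n$, is a translate of $\rho W_F$ for some $\rho\neq0$.
\end{theorem}

For $r=1$ embeddedness cannot be dropped, by the examples of Wente \cite{W} and Hsiang \cite{Hs}. Yau \cite[Problem 31]{Y} asked whether it can be dropped for $r=2$ and $F\equiv1$. This was settled only recently. F.~Li \cite{LiF} treated $n=3$ by means of \cite{HS}, and You and Zhang treated all dimensions:

\begin{theorem}\label{YZ}(\cite{YZ})
A closed hypersurface with constant scalar curvature is a round sphere.
\end{theorem}

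Their argument applies equally to $H_r$ for $r\geq2$. A second approach, through winding numbers, is given in a later version of \cite{LiF}. By an affine change of coordinates these results cover the case in which $W_F$ is an ellipsoid. Our main theorem covers every norm satisfying \eqref{convex}.

\begin{theorem}\label{main}
Let $X\colon M\to\R^{n+1}$ be a closed hypersurface, not assumed to be embedded, on which $H^F_r$ is constant for some $2\leq r\leq n$. Suppose that $W_F$ is centrally symmetric. Then $X$ is an embedding onto a translate of $\rho W_F$, where $\rho=-1/H^F_1$ is constant. If $2r\geq n+2$, the same holds without the symmetry assumption.
\end{theorem}

A \emph{filling} of $(X,\nu)$ is a compact manifold $D$ with $\partial D=M$, together with an immersion $f\colon D\to\R^{n+1}$ which extends $X$ and has $\nu$ as its inner normal. As Pinkall observed in the isotropic case \cite[p.~452]{R}, a filling can replace embeddedness in the integral proofs. So the difficulty is to find one.

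Gromov \cite[p.~23]{Gr} constructs a filling when more than $(n+1)/2$ principal curvatures are nonnegative, and the last sentence of Theorem \ref{main} could also be derived from his result. You and Zhang construct one when the first Newton transformation $(\operatorname{tr}h)I-h$ is positive. Both proofs sweep $M$ by parallel hyperplanes and must prevent two sheets of a section from colliding. In \cite{YZ} this is possible because all sections are mean convex. In the situation of Theorem \ref{main}, the trace of $h_p$ on a section is known to be positive only for an inner product that depends on $\nu(p)$. Two sheets which touch inside a section are in general transversal in $\R^{n+1}$, so their two traces cannot be compared, and the argument breaks down.

We prove a filling theorem in which only \emph{parallel} sheets are compared. Call $(p,q)\in M\times M$ a \emph{facing pair} if
\[
\nu(q)=-\nu(p)\quad\text{and}\quad X(q)-X(p)=\ell\,\nu(p)\ \text{ for some }\ell\geq0 .
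\]
For such a pair, $h_p$ and $h_q$ are quadratic forms on the same space.

\begin{theorem}\label{fill}
A closed hypersurface has a filling provided that
\begin{enumerate}
\item[(i)] $h_p$ has a positive eigenvalue for every $p\in M$;
\item[(ii)] $h_p+h_q$ has at least two positive eigenvalues for every facing pair $(p,q)$.
\end{enumerate}
\end{theorem}

\begin{remark}
In particular it suffices to have (i), and (ii) for all pairs with opposite normals. This condition is affinely invariant. By Lemma \ref{pairs} it holds if the first Newton transformation is positive definite, and also if more than $(n+1)/2$ principal curvatures are positive. Thus Theorem \ref{fill} contains the strict forms of both filling theorems above, and we obtain a new proof of Theorem \ref{YZ}.
\end{remark}

\begin{remark}
We do not know whether Theorem \ref{main} holds when $W_F$ is not centrally symmetric and $2\leq r\leq(n+1)/2$.
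\end{remark}

The idea behind Theorem \ref{fill} is the following. If $D$ exists, the constant sheaf on $M$ is the quotient of the constant sheaf on $D$ by the one on $\Int D$. The microsupports of these two sheaves are the inner and the outer half of the conormal bundle of $M$. In Section \ref{split} we construct such a decomposition without knowing $D$, by moving one half away from the other in small steps. Each step has an obstruction in degree one, while by (ii) facing pairs contribute only in degrees at least two. In Section \ref{pffill} we find $D$ in the \'etale space of one of the two pieces.

\section{Preliminaries}

\begin{lemma}\label{garding}
Let $X$ be a closed hypersurface with $h>0$ at some point and $H^F_r>0$ everywhere, where $r\geq2$. Then at every point
\begin{equation}\label{maclaurin}
H^F_1\geq(H^F_r)^{1/r},\qquad H^F_{r-1}\geq(H^F_r)^{(r-1)/r},
\end{equation}
and moreover $\lambda_r>0$ and $\lambda_2+\cdots+\lambda_n>0$.
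\end{lemma}

\begin{proof}
The inequalities \eqref{maclaurin} and the positivity of $\sigma_1,\dots,\sigma_r$ follow from G{\aa}rding's work \cite{G}; see \cite[Lemma 2.1]{HLMG}. The polynomial $\prod(t-\lambda_i)$ has only real roots and at least $r$ sign changes, so $\lambda_r>0$ by Descartes' rule. Finally $\sigma_1^2=\sum\lambda_i^2+2\sigma_2>\lambda_1^2$, so $\sigma_1>\lambda_1$.
\end{proof}

\begin{lemma}\label{pairs}
Conditions (i) and (ii) of Theorem \ref{fill} hold in each of the following cases:
\begin{enumerate}
\item[(a)] $W_F$ is centrally symmetric and $\lambda_2+\cdots+\lambda_n>0$ on $M$;
\item[(b)] $\lambda_r>0$ on $M$ for some $r$ with $2r\geq n+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\lambda_i(p)$ are the eigenvalues of the form $h_p$ relative to the inner product $g_p=\langle A_F(\nu(p))^{-1}\cdot,\cdot\rangle$. This gives (i) in both cases. Let $\nu(q)=-\nu(p)$.

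In case (a), $F$ is the sum of an even function and a linear function. Hence $A_F(-x)=A_F(x)$ and $g_p=g_q$. The $g_p$-trace of $h_p$ on any hyperplane of $\nu(p)^\perp$ is at least $\lambda_2+\cdots+\lambda_n>0$, and the same is true of $h_q$. So $h_p+h_q$ is not negative semidefinite on any hyperplane, which is (ii).

In case (b), $h_p$ and $h_q$ are positive definite on two $r$-dimensional subspaces, and these meet in dimension at least $2r-n\geq2$.
\end{proof}

We next collect the facts on sheaves that we need, all from \cite{KS}. Let $\kk=\mathbb Z/2$. A \emph{complex} on a real analytic manifold is an object of the bounded derived category of $\R$-constructible sheaves of $\kk$-vector spaces. This class is closed under cones, external products, analytic inverse images, and direct images by analytic maps that are proper on the support \cite[\S8.4]{KS}. For a locally closed set $Z$, we write $\kk_Z$ for the constant sheaf on $Z$ extended by zero. All triangles are distinguished.

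We write $\MS(\cK)$ for the microsupport of $\cK$ \emph{with the zero section removed}, and we identify covectors that differ by a positive factor. Thus on $\R^{n+1}$ it is a subset of $\R^{n+1}\times S^n$. By its definition, if $\psi$ is smooth near $x$ and $\dif\psi(x)\neq0$, then
\begin{equation}\label{def}
\bigl(\RG_{\{\psi\geq\psi(x)\}}\cK\bigr)_x=0\quad\text{unless}\quad(x,\dif\psi(x))\in\MS(\cK).
\end{equation}
\begin{enumerate}
\item[(S1)] In a triangle, the microsupport of each term lies in the union of those of the other two. If $\MS(\cK)=\emptyset$, the cohomology sheaves of $\cK$ are locally constant \cite[5.1.3, 5.4.5]{KS}.
\item[(S2)] If $\dif s\neq0$, then $\MS(\kk_{\{s\geq0\}})=\MS(\kk_{\{s<0\}})=\{(x,\dif s(x)):s(x)=0\}$ \cite[\S5.3]{KS}.
\item[(S3)] If $g$ is proper on the support of $\cK$ and $(y,\xi)\in\MS(\mathrm Rg_*\cK)$, then for some $x\in g^{-1}(y)$ the covector $\xi\circ\dif g_x$ is zero or lies in $\MS(\cK)$. With zero sections included, the microsupport of an external product lies in the product of the microsupports \cite[5.4.4, 5.4.1]{KS}.
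\item[(S4)] Let $s$ be a proper submersion onto an open interval containing $a<b$. If $(x,\dif s(x))\notin\MS(\cK)$ whenever $a\leq s(x)<b$, then $\RG(\{s<b\};\cK)\to\RG(\{s<a\};\cK)$ is an isomorphism \cite[5.4.19]{KS}.
\end{enumerate}

Let $B_t\subset\R^{n+1}$ be the closed Euclidean ball of radius $t\geq0$ about the origin. For a complex $\cK$ on $\R^{n+1}$, let $T_t\cK$ be the derived direct image of $\cK\boxtimes\kk_{B_t}$ under addition. The functor $T_t$ preserves triangles. Since the fibres of the addition map $B_t\times B_{t'}\to B_{t+t'}$ are compact and convex, $T_tT_{t'}\cong T_{t+t'}$. By (S2) and (S3),
\begin{equation}\label{flow}
\MS(T_t\cK)\subset\{(x-t\xi,\xi):(x,\xi)\in\MS(\cK)\}.
\end{equation}
These functors come from \cite{GKS} and \cite{KS2}. It is a familiar principle in symplectic topology that morphism groups change along such a flow only at Reeb chords, in a degree given by the index of the chord; see \cite{LiW} and \cite{Ku}. Facing pairs are the relevant chords here, and we prove what we use.

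\section{Double normals and a splitting of the constant sheaf}\label{split}

In this section $X$ satisfies (ii). We assume in addition that $M$ and $X$ are real analytic and that $X$ has normal crossings, meaning that the normals at distinct points with the same image are linearly independent. These two assumptions will be removed in Section \ref{pffill}.

For $s\in\R$ put
\[
e(p,s)=X(p)+s\nu(p),\qquad\Lambda^\pm_s=\{(e(p,s),\pm\nu(p)):p\in M\}.
\]
The map in \eqref{flow} sends $\Lambda^+_s$ to $\Lambda^+_{s-t}$ and $\Lambda^-_s$ to $\Lambda^-_{s+t}$.

Let $L$ be the set of all $\ell>0$ such that $\ell^2$ is a critical value of $|X(p)-X(q)|^2$ on $M\times M$. These are the lengths of the double normals, and by analyticity there are finitely many. If $\Lambda^+_a$ meets $\Lambda^-_b$, there are points with $\nu(q)=-\nu(p)$ and $X(q)-X(p)=(a+b)\nu(p)$. Normal crossings exclude $a+b=0$, so $|a+b|\in L$. Likewise, if $a\neq b$ and $\Lambda^+_a$ meets $\Lambda^+_b$, or $\Lambda^-_a$ meets $\Lambda^-_b$, then $|a-b|\in L$.

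Choose $\eps>0$ smaller than every element of $L$, with $\eps\mathbb Z\cap L=\emptyset$. Then
\begin{equation}\label{disjoint}
\begin{gathered}
\text{the sets $\Lambda^+_{i\eps}$, $\Lambda^-_{j\eps}$ ($i,j\in\mathbb Z$) are pairwise disjoint},\\
\Lambda^+_c\cap\Lambda^-_0=\emptyset\quad\text{for }|c|\leq\eps .
\end{gathered}
\end{equation}
The set of facing pairs is compact. So we may also require that $2\eps|h|<1$ on $M$, and that for all facing pairs $(p,q)$ and all $|c|\leq\eps$,
\begin{equation}\label{two}
h_p(I-ch_p)^{-1}+h_q\quad\text{has at least two positive eigenvalues.}
\end{equation}

From now on we regard $e$ as a map on $M\times(-2\eps,2\eps)$, where it is a local diffeomorphism. For an interval $J\subset[-\eps,\eps]$ set
\[
\cC_J=e_!\,\kk_{M\times J},\qquad\cG=\cC_{\{0\}}=X_*\kk_M .
\]
By (S2) and (S3),
\begin{equation}\label{collar}
\begin{gathered}
\MS(\cC_{[a,b]})\subset\Lambda^+_a\cup\Lambda^-_b,\\
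\MS(\cC_{[a,b)})\subset\Lambda^+_a\cup\Lambda^+_b,\qquad
\MS(\cC_{(a,b]})\subset\Lambda^-_a\cup\Lambda^-_b .
\end{gathered}
\end{equation}
For a complex $\cK$ on $\R^{n+1}$ let
\[
\mu_{p,c}(\cK)=\bigl(\RG_{\{s\geq c\}}\,e^{-1}\cK\bigr)_{(p,c)} .
\]
By \eqref{def}, this vanishes unless $(e(p,c),\nu(p))\in\MS(\cK)$.

\begin{lemma}\label{ext}
Let $-\eps\leq a<b\leq\eps$. Suppose that $\Lambda^+_c$ meets $\MS(\cK)$ for only finitely many $c\in[a,b)$, and that $H^i\mu_{p,c}(\cK)=0$ for all $i\leq1$, $p\in M$ and $c\in[a,b)$. Then $\Hom(\cC_{[a,b)},\cK[1])=0$.
\end{lemma}

\begin{proof}
In view of the exact sequences $0\to\cC_{[a,c)}\to\cC_{[a,b)}\to\cC_{[c,b)}\to0$, we may subdivide the interval and assume that $\Lambda^+_c\cap\MS(\cK)=\emptyset$ for $a<c<b$. Since $e$ is a local diffeomorphism, adjunction gives
\[
\RHom(\cC_{[a,b)},\cK)\cong\RG\bigl(\{s<b\};\RG_{\{s\geq a\}}e^{-1}\cK\bigr).
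\]
By (S4), the corresponding complex for $[c,b)$ vanishes when $a<c<b$. So the displayed complex does not change if $b$ is replaced by $c$. Letting $c$ decrease to $a$, we find that it is the cohomology of the compact set $M\times\{a\}$ with coefficients in a complex whose stalks are the $\mu_{p,a}(\cK)$. It therefore vanishes in degrees $\leq1$.
\end{proof}

Note that $T_t\cG=\mathrm Rg_*\kk_{M\times B_t}$, where $g\colon M\times\R^{n+1}\to\R^{n+1}$ is $g(q,z)=X(q)+z$.

\begin{lemma}\label{tube}
$T_\eps\cG\cong\cC_{[-\eps,\eps]}$.
\end{lemma}

\begin{proof}
The embedding $(p,s)\mapsto(p,s\nu(p))$ of $M\times[-\eps,\eps]$ in $M\times B_\eps$ induces a morphism $T_\eps\cG\to\cC_{[-\eps,\eps]}$. On the stalk at $y$, it is the restriction in cohomology from $\{p:|X(p)-y|\leq\eps\}$ to the set of critical points of $|X-y|^2$ in this sublevel set. At such a point $y=e(p,s)$ with $|s|\leq\eps$, and the Hessian is $2(I-sh_p)>0$. By the gradient flow, each component of the sublevel set is contractible and contains exactly one critical point. So the morphism is an isomorphism.
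\end{proof}

The next lemma is where the two positive eigenvalues are used.

\begin{lemma}\label{degree}
Let $t\geq\eps$, $|c|\leq\eps$ and $p\in M$, and suppose that $(e(p,c),\nu(p))\notin\Lambda^+_{-t}$. Then $H^i\mu_{p,c}(T_t\cG)=0$ for $i\leq1$.
\end{lemma}

\begin{proof}
Let $x=e(p,c)$. The local inverse of $e$ at $(p,c)$ makes $s$ a function near $x$. Its gradient at $x$ is $\nu(p)$, and its Hessian on $\nu(p)^\perp$ is $-h_p(I-ch_p)^{-1}$. Put $\theta=s\circ g-c$. Since $M\times B_t$ is compact,
\[
\mu_{p,c}(T_t\cG)\cong\RG\bigl(g^{-1}(x);\RG_{\{\theta\geq0\}}\kk_{M\times B_t}\bigr).
\]
It suffices to show that the stalk of the coefficient complex at each $(q,z)\in g^{-1}(x)$ vanishes in degrees $\leq1$.

By \eqref{def} and (S2), this stalk is zero unless $\nu(q)=\pm\nu(p)$ and $z=-t\nu(p)$. The sign $+$ would give $(x,\nu(p))\in\Lambda^+_{-t}$, which is excluded. So we may assume that $\nu(q)=-\nu(p)$ and $X(q)-X(p)=(t+c)\nu(p)$. Then $(p,q)$ is a facing pair. The function $\theta(\cdot,z)$ on $M$ has a critical point at $q$, with value $0$ and Hessian
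\[
-h_p(I-ch_p)^{-1}-h_q .
\]
By \eqref{two}, this Hessian is negative definite on a $2$-plane.

Take coordinates $(u,v)$ on $M\times B_t$ centred at $(q,z)$. Here $u\in\R^2$ consists of two coordinates of $M$ along that plane, and the remaining coordinates $v$ range over a half-space. The point $(q,z)$ has a basis of neighbourhoods $U=\{|u|<\eta\}\times U'$, with $U'$ a half-ball, on which $\theta$ is concave in $u$ and is negative for $|u|\geq\eta/2$. For each $v\in U'$, the set $\{u:\theta(u,v)\geq0\}$ is then a convex, possibly empty, subset of $\{|u|<\eta/2\}$. Hence every point of $U\cap\{\theta<0\}$ can be joined within this set to the connected subset $\{\eta/2\leq|u|<\eta\}\times U'$. Thus $U\cap\{\theta<0\}$ is nonempty and connected. As $U$ is contractible, $H^i(U,U\cap\{\theta<0\};\kk)=0$ for $i\leq1$. The cohomology of the stalk is the direct limit of these groups.
\end{proof}

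\begin{proposition}\label{splitting}
For every integer $j\geq0$ there is a triangle $\cB_j\to\cA_j\to\cG\xrightarrow{+1}$ on $\R^{n+1}$ with
\[
\MS(\cA_j)\subset\Lambda^+_0\cup\Lambda^-_{j\eps},\qquad
\MS(\cB_j)\subset\Lambda^-_0\cup\Lambda^-_{j\eps}.
\]
\end{proposition}

\begin{proof}
We construct by induction the triangle together with a morphism $\alpha_j\colon T_{j\eps}\cG\to\cA_j$ such that
\begin{equation}\label{alpha}
\MS(\cone\alpha_j)\subset\bigcup_{i=0}^j\Lambda^+_{-i\eps}.
\end{equation}
For $j=0$ take $\cA_0=\cG$, $\cB_0=0$ and $\alpha_0=\mathrm{id}$. Suppose that the data are given for $j$, and put $t=(j+1)\eps$. By \eqref{flow},
\[
\MS(T_\eps\cA_j)\subset\Lambda^+_{-\eps}\cup\Lambda^-_t,\qquad
\MS(T_\eps\cB_j)\subset\Lambda^-_\eps\cup\Lambda^-_t .
\]

{\it Step 1}. Using Lemma \ref{tube}, let $\gamma$ be the composition
\[
T_\eps\cA_j\to T_\eps\cG\cong\cC_{[-\eps,\eps]}\to\cC_{[-\eps,0]}.
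\]
Define $\cB_{j+1}$ by the triangle
\begin{equation}\label{defB}
\cB_{j+1}\to T_\eps\cA_j\xrightarrow{\ \gamma\ }\cC_{[-\eps,0]}\xrightarrow{+1}.
\end{equation}
By (S1) and \eqref{collar}, $\MS(\cB_{j+1})\subset\Lambda^+_{-\eps}\cup\Lambda^-_0\cup\Lambda^-_t$. The octahedral axiom gives a second triangle
\[
T_\eps\cB_j\to\cB_{j+1}\to\cC_{(0,\eps]}\xrightarrow{+1},
\]
so also $\MS(\cB_{j+1})\subset\Lambda^-_\eps\cup\Lambda^-_0\cup\Lambda^-_t$. Intersecting the two bounds and using \eqref{disjoint}, we obtain $\MS(\cB_{j+1})\subset\Lambda^-_0\cup\Lambda^-_t$.

{\it Step 2}. We claim that
\begin{equation}\label{obstruction}
\Hom(\cC_{[-\eps,0)},\cB_{j+1}[1])=0 .
\end{equation}
Let $c\in[-\eps,0)$, and suppose that $\zeta=(e(p,c),\nu(p))$ lies in $\MS(\cB_{j+1})$. By \eqref{disjoint}, $\zeta\in\Lambda^-_t$. Hence $t+c\in L$, which leaves finitely many values of $c$. Moreover, $\zeta$ lies in none of the other sets $\Lambda^\pm_{i\eps}$. Therefore $\mu_{p,c}$ vanishes on $\cC_{[-\eps,0]}$ and, by \eqref{alpha}, on the cone of $T_\eps\alpha_j$. It follows that
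\[
\mu_{p,c}(\cB_{j+1})\cong\mu_{p,c}(T_\eps\cA_j)\cong\mu_{p,c}(T_t\cG).
\]
By Lemma \ref{degree} this vanishes in degrees $\leq1$. So Lemma \ref{ext} gives \eqref{obstruction}.

{\it Step 3}. By \eqref{defB} and \eqref{obstruction}, the inclusion $\cC_{[-\eps,0)}\to\cC_{[-\eps,0]}$ equals $\gamma\circ\beta$ for some morphism $\beta\colon\cC_{[-\eps,0)}\to T_\eps\cA_j$. Set $\cA_{j+1}=\cone\beta$. Then
\[
\MS(\cA_{j+1})\subset\Lambda^+_{-\eps}\cup\Lambda^+_0\cup\Lambda^-_t .
\]
The cone of $\gamma\circ\beta$ is $\cG$, so the octahedral axiom yields the required triangle $\cB_{j+1}\to\cA_{j+1}\to\cG\xrightarrow{+1}$. This triangle shows that
\[
\MS(\cA_{j+1})\subset\Lambda^-_0\cup\Lambda^+_0\cup\Lambda^-_t .
\]
Intersecting again, we obtain $\MS(\cA_{j+1})\subset\Lambda^+_0\cup\Lambda^-_t$.

Finally, let $\alpha_{j+1}$ be $T_\eps\alpha_j$ followed by $T_\eps\cA_j\to\cA_{j+1}$. Its cone lies in a triangle with $T_\eps(\cone\alpha_j)$ and $\cC_{[-\eps,0)}[1]$. Hence \eqref{alpha} holds for $j+1$.
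\end{proof}

\section{Proof of Theorem \ref{fill}}\label{pffill}

Let $X$ satisfy (i) and (ii). Until the last step we keep the assumptions and notation of Section \ref{split}. Choose $R$ with $e(M\times[-\eps,\eps])\subset\Int B_R$, and let $\Omega=\Int B_{2R}$. Apply Proposition \ref{splitting} with $j\eps>3R$. We obtain a triangle
\[
\cG[-1]\xrightarrow{\ \delta\ }\cB\to\cA\to\cG
\]
such that $\MS(\cA)\subset\Lambda^+_0$ and $\MS(\cB)\subset\Lambda^-_0$ over $\Omega$.

By \eqref{disjoint} and Lemma \ref{ext}, $\Hom(\cC_{[0,\eps)},\cB[1])=0$. So $\delta$ factors as
\[
\cG[-1]\to\cC_{(0,\eps)}\xrightarrow{\ \tau\ }\cB ,
\]
where the first arrow is the connecting morphism of $0\to\cC_{(0,\eps)}\to\cC_{[0,\eps)}\to\cG\to0$.

For $x\in\Omega$ write $X^{-1}(x)=\{p_1,\dots,p_m\}$, where $m\geq0$. Let $s_i$ be the function near $x$ obtained from $s$ by the local inverse of $e$ at $(p_i,0)$. By normal crossings, $s_1,\dots,s_m$ are part of a coordinate system centred at $x$. On a small coordinate cube $U$ about $x$, the sheaf $\bigoplus_i\kk_{\{s_i>0\}}$ is a subsheaf of $\cC_{(0,\eps)}$.

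\begin{lemma}\label{local}
If $U$ is small enough, then for some $d\geq0$
\[
H^0(\cB)|_U\cong\bigoplus_{i=1}^m\kk_{\{s_i>0\}}\oplus\kk_U^{\,d},
\]
where the first $m$ summands are included by $\tau$.
\end{lemma}

\begin{proof}
On $U$ we have $\cG=\bigoplus_i\kk_{\{s_i=0\}}$, and $\delta$ is the composition
\[
\bigoplus_i\kk_{\{s_i=0\}}[-1]\to\bigoplus_i\kk_{\{s_i>0\}}\xrightarrow{\ \tau\ }\cB .
\]
Let $\cK$ be the cone of the second arrow. Then $\MS(\cK)\subset\Lambda^-_0$. The octahedral axiom gives a triangle $\bigoplus_i\kk_{\{s_i\geq0\}}\to\cA\to\cK\xrightarrow{+1}$, so also $\MS(\cK)\subset\Lambda^+_0$. Thus $\MS(\cK)=\emptyset$, and the cohomology sheaves of $\cK$ are constant of finite rank. In the exact sequence
\[
H^{-1}(\cK)\to\bigoplus_i\kk_{\{s_i>0\}}\to H^0(\cB)\to H^0(\cK)\to0
\]
the first arrow is zero, because $\kk_{\{s_i>0\}}$ has no nonzero section over $U$. After shrinking $U$, a basis of $H^0(\cK)$ lifts to $H^0(\cB)$, and the sequence splits.
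\end{proof}

We finish the proof in three steps.

{\it Step 1: a manifold with corners}. Let $f\colon Z\to\Omega$ be the \'etale space of $H^0(\cB)|_\Omega$. Recall that $\kk$ has two elements. By Lemma \ref{local}, $f^{-1}(U)$ is the disjoint union of finitely many open sheets $Z_{I,v}$, indexed by $I\subset\{1,\dots,m\}$ and $v\in\kk^d$. The sheet $Z_{I,v}$ consists of the germs whose $i$-th component is $1$ exactly for $i\in I$ and whose last component is $v$. It is mapped homeomorphically onto
\[
\{y\in U:s_i(y)>0\text{ for all }i\in I\}.
\]
So $Z$ is a Hausdorff manifold. We give it the flat metric pulled back by $f$.

Let $\bar Z$ be the part over $\Omega$ of the metric completion of $Z$, taken component by component. Over $U$, this completes each sheet to a copy of $\{y\in U:s_i(y)\geq0,\ i\in I\}$. Different sheets remain disjoint, since a path between them must leave $f^{-1}(U)$. Thus $\bar Z$ is a manifold with corners, and $f$ extends to a proper immersion $\bar Z\to\Omega$. Each boundary face is locally a piece of $X$, with inner normal $\nu$.

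The morphism $\tau$ defines a lift $M\times(0,\eps)\to Z$ of $e$. By Lemma \ref{local}, this lift extends to $M\times[0,\eps)$, and it maps a neighbourhood of $(p_i,0)$ diffeomorphically onto the completed sheet $Z_{\{i\},0}$. Consequently it embeds $M=M\times\{0\}$ in $\partial\bar Z$ as a compact open subset without corner points.

{\it Step 2: there is no other boundary}. Let $D$ be the component of $f^{-1}(B_R)\subset\bar Z$ containing $M$. It is a compact manifold with corners. We show that $N=\partial D\setminus M$ is empty, by a shortest path argument in the manner of Frankel \cite{Fr}.

Suppose not. Then $N$ is compact, and there is a shortest path in $D$ from $M$ to $N$. Let $p\in M$ and $q\in N$ be its ends and $\ell>0$ its length. The path meets $\partial D$ only at its ends, so it is a straight segment. Its midpoint $z$ has distance $\ell/2$ from $\partial D$. Hence $f$ has an inverse branch through $z$ on the open ball of radius $\ell/2$ about $f(z)$.

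Near $f(q)$, this ball lies on the inner side of every face through $q$. So the inner normals of all these faces point to $f(z)$. They are linearly independent, so there is only one such face. The same holds at $p$. Thus the segment leaves $\partial D$ along the inner normal at both ends.

Write $h_q$ for the second fundamental form of the face at $q$. For small $w\perp\nu(p)$, the parallel segment displaced by $w$ joins $M$ to $N$ in $D$ and has length
\[
\ell-\tfrac12(h_p+h_q)(w,w)+o(|w|^2).
\]
Therefore $h_p+h_q\leq0$. If the face at $q$ is a piece of $X$, we have a facing pair which contradicts (ii). Otherwise the face lies over $\partial B_R$. Then $h_q>0$, so $h_p<0$, which contradicts (i). Hence $\partial D=M$, and $(D,f)$ is a filling.

{\it Step 3: the general case}. Let $X$ be any closed hypersurface satisfying (i) and (ii). These conditions persist under $C^2$-small perturbations, because a limit of facing pairs is a facing pair. So they hold for $X+\eta\nu$ when $\eta>0$ is small.

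By Whitney's theorem, $M$ is diffeomorphic to an analytic submanifold of a Euclidean space, on which polynomial maps are $C^\infty$-dense. Immersions with normal crossings are open and dense among all immersions of $M$ \cite[Chapter III, \S3]{GG}. So there is an analytic immersion $X'$ with normal crossings, satisfying (i) and (ii), as close as we wish to $X+\eta\nu$. By Steps 1 and 2, $X'$ has a filling $D'$.

After a reparametrization, $X'=X+\psi\nu$ with $\psi$ a small positive smooth function. Attach to $D'$ the collar $\{(p,s):0\leq s\leq\psi(p)\}$, immersed by $X(p)+s\nu(p)$. The two pieces lie on opposite sides of $X'$, so the result is a filling of $X$. This proves Theorem \ref{fill}.\qed

\section{An integral inequality for immersed hypersurfaces}

The Minkowski formulas of He and Li hold for immersions:

\begin{theorem}\label{mink}(\cite{HL})
For every closed hypersurface and every $1\leq r\leq n$,
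\[
\int_M\bigl(H^F_{r-1}\,F\circ\nu+H^F_r\langle X,\nu\rangle\bigr)\dif A=0 .
\]
\end{theorem}

The Heintze--Karcher type inequality of \cite{HLMG} was proved for embeddings. We adapt its proof, which goes back to Montiel and Ros \cite{MR}, to a filling.

\begin{theorem}\label{HK}
Let $X$ be a closed hypersurface which has a filling and satisfies $H^F_1>0$. Then
\begin{equation}\label{hk}
\int_M\frac{F\circ\nu}{H^F_1}\dif A\geq-\int_M\langle X,\nu\rangle\dif A .
\end{equation}
Equality holds if and only if $H^F_1$ is constant and $X$ is an embedding onto a translate of $\rho W_F$, where $\rho=-1/H^F_1$.
\end{theorem}

\begin{proof}
Let $(D,f)$ be the filling, with the flat metric pulled back by $f$, and let $V$ be its volume. By the divergence theorem, the right side of \eqref{hk} is $(n+1)V$.

Consider the open set of all $(p,t)\in M\times(0,\infty)$ for which the segment from $X(p)$ to $X(p)+t\phi(\nu(p))$ lifts to a path that starts at $p$ and then stays in $\Int D$. Let $\Psi(p,t)$ be the end of this path. Since $f\circ\Psi=X+t\phi\circ\nu$, the Jacobian of $\Psi$ is $F(\nu)\prod_i|1-t\lambda_i|$.

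We claim that every $y\in\Int D$ equals $\Psi(p,t)$ for some $(p,t)$ with $t\lambda_1(p)\leq1$. Let $K$ be the convex body bounded by $W_F$. Let $t$ be the largest number for which $f|_{\Int D}$ has an inverse branch through $y$ on the interior of $f(y)-tK$. This branch is $1$-Lipschitz, so it extends to the closed body. By maximality, it sends some boundary point to a point $p\in M$. Near $X(p)$ the body lies on the inner side of the sheet through $p$. So its inner normal there is $\nu(p)$, which means that $X(p)=f(y)-t\phi(\nu(p))$. Comparing second fundamental forms gives $h_p\leq t^{-1}A_F(\nu(p))^{-1}$. This proves the claim.

We have $\lambda_1\geq H^F_1>0$. By the area formula and the inequality of arithmetic and geometric means,
\begin{align*}
V&\leq\int_M\int_0^{1/\lambda_1}\prod_i(1-t\lambda_i)\,F\circ\nu\,\dif t\,\dif A\\
&\leq\int_M\int_0^{1/H^F_1}(1-tH^F_1)^n\,F\circ\nu\,\dif t\,\dif A
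=\frac1{n+1}\int_M\frac{F\circ\nu}{H^F_1}\dif A .
\end{align*}

If equality holds, then $\lambda_1=\cdots=\lambda_n$ everywhere, so $-\dif(\phi\circ\nu)=H^F_1\,\dif X$. Taking the exterior derivative gives $\dif H^F_1\wedge\dif X=0$. As $n\geq2$, $H^F_1$ is constant. Hence $X=a+\rho\,\phi\circ\nu$ for a constant vector $a$. The map $\nu\colon M\to S^n$ is then a local diffeomorphism, hence a covering, hence a diffeomorphism. So $X$ embeds $M$ onto $a+\rho W_F$. Conversely, if $H^F_1$ is constant, equality follows from Theorem \ref{mink} with $r=1$.
\end{proof}

Together with Lemma \ref{pairs} and Theorem \ref{fill}, this gives the inequality under a pointwise hypothesis alone.

\begin{corollary}
If $W_F$ is centrally symmetric, then \eqref{hk} and its equality statement hold for every closed hypersurface with $\lambda_2+\cdots+\lambda_n>0$.
\end{corollary}

\section{Proof of Theorem \ref{main}}

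At a point where $|X|$ is maximal, $h$ is definite. If it is negative definite, we replace $\nu$ by $-\nu$ and $F(x)$ by $F(-x)$. This changes $S_F$ to $-S_F$ and $W_F$ to $-W_F$, so it affects neither the hypotheses nor the conclusion. We may therefore assume that $h>0$ at some point. Then $H^F_r=c^r$ for a constant $c>0$.

By Lemma \ref{garding}, we have $\lambda_r>0$, $\lambda_2+\cdots+\lambda_n>0$ and $H^F_1\geq c$ on $M$. Whether $W_F$ is centrally symmetric or $2r\geq n+2$, Lemma \ref{pairs} and Theorem \ref{fill} show that $X$ has a filling. So Theorem \ref{HK} applies. On the other hand, Theorem \ref{mink} and \eqref{maclaurin} give
\[
-\int_M\langle X,\nu\rangle\dif A=\frac1{c^r}\int_MH^F_{r-1}\,F\circ\nu\,\dif A
\geq\frac1c\int_MF\circ\nu\,\dif A\geq\int_M\frac{F\circ\nu}{H^F_1}\dif A .
\]
Thus equality holds in \eqref{hk}, and $X$ is an embedding onto a translate of $\rho W_F$ with $\rho=-1/H^F_1$.\qed

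\end{document}
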